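# The Poincaré lemma for locally integrable structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Nirenberg's complex Frobenius theorem, the differential complex of a Levi-flat structure is locally exact. We determine all smooth locally integrable structures, of any rank and corank, whose complex is exact at a point in every positive degree. Two conditions on a map $Z$ formed by first integrals are necessary and sufficient: the image of $Z$ contains the small analytic discs attached to it, and cycles near a fibre of $Z$ bound near that fibre with a polynomial isoperimetric inequality. For real analytic structures, and for smooth structures of rank at most three, the second condition can be replaced by local acyclicity of the fibres. As an application, we answer Nirenberg's question on analytic families of Frobenius structures in the negative.

**Contents**

1. Introduction
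2. An initial normalization and a smoothing operator
3. Analytic discs and local hulls
4. The proof of sufficiency
5. The proof of necessity
6. The proof for analytic structures and for rank at most three
7. Analytic families of Frobenius structures

Appendix A. Filling cycles at a given scale

## 1. Introduction

Consider a smooth subbundle $S$ of rank $n$ of the complexified tangent bundle of an open set in $\mathbf R^{m+n}$, where $m,n\ge1$. It is *locally integrable* if near each point it is the annihilator of independent differentials $dZ_1,\dots,dZ_m$. The $Z_k$ are *first integrals*, $m$ is the *corank*, and we write $Z=(Z_1,\dots,Z_m)$. The exterior derivative induces a complex
$$\mathbb L\colon C^\infty(\Lambda^qS^*)\to C^\infty(\Lambda^{q+1}S^*).$$
We say that *the Poincaré lemma holds at $p_0$* if, for every $q\ge1$, every germ at $p_0$ of a smooth $\mathbb L$-closed $q$-form equals $\mathbb Lu$ for a smooth germ $u$.

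When $S+\overline S$ is an involutive bundle, Nirenberg's theorem [Ni] turns $\mathbb L$ into $\mathcal D=d_t+\overline\partial$, and the Poincaré lemma holds. Homotopy formulae for $\mathcal D$ underlie Gong's version of that theorem with parameter [Go]; see Yao [Ya] for sharp regularity. Lewy's operator shows that the lemma fails in general. We ask for which structures it holds.

An analytic disc is *attached* to $A\subset\mathbf C^m$ if it is a bounded holomorphic map of the unit disc whose radial limits lie in $A$ almost everywhere. Below, $U$ and $V\subset U$ denote neighborhoods of $p_0$.

**(C)** For every $U$ there is $V$ such that every disc attached to $Z(V)$ is contained in $Z(U)$.

**(H)** For every compact $U$ there is a compact $V$ such that the restriction map
$$\tilde H^j(U\cap Z^{-1}(z))\to \tilde H^j(V\cap Z^{-1}(z))$$
is zero for all $z\in\mathbf C^m$ and $j\ge0$.

Here $\tilde H$ is reduced Čech cohomology with real coefficients. We will see that (C) is equivalent to asking that the polynomial hull of $Z(V)$ lie in $Z(U)$.

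**Theorem 1.1.** *Let $S$ be locally integrable, of any corank. Assume that $Z$ is real analytic, or that $n\le3$. Then the Poincaré lemma holds at $p_0$ if and only if* (C) *and* (H) *hold.*

For all smooth structures we use a metric form of (H). A *chain* in a set is a real current of finite mass $\mathbf M$ with compact support in that set. A *cycle* is a chain $\gamma$ with $\partial\gamma=0$, or with $\gamma(1)=0$ if it has dimension $0$.

**(F)** For every $U$ there are $V$ and $N\geq 1$ with the following property. For $z\in\mathbf C^m$ and $0<\epsilon\le1/2$, every cycle $\gamma$ in $V\cap\{|Z-z|<\epsilon^N\}$ bounds a chain $\Gamma$ in $U\cap\{|Z-z|<\epsilon\}$ with
$$\mathbf M(\Gamma)\le\epsilon^{-N}\mathbf M(\gamma).$$

Our main theorem is as follows.

**Theorem 1.2.** *Let $S$ be a smooth locally integrable structure of any rank and corank. The Poincaré lemma holds at $p_0$ if and only if* (C) *and* (F) *hold.*

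No assumption is made on the Levi form or on the rank of $S+\overline S$. Some special cases show the roles of the conditions.

- In Nirenberg's normal form, $Z$ is a projection onto $\mathbf C^a\times\mathbf R^{m-a}$, and all the conditions are evident. In Theorem 1.1 it suffices that $Z$ become such a projection after a *homeomorphism* of the source. An example is $Z=x+i(|x|^2+|t|^2)t$ with $x,t\in\mathbf R^m$, for which the rank of $S+\overline S$ drops at the origin.
- For a generic CR submanifold, $Z$ is an embedding. Thus (F) is automatic and (C) is the only condition.
- For $m=1$, (C) is automatic and only the fibres matter.

Nirenberg [Ni] asked whether an analytic family of $C^\infty$ complex Frobenius structures can be normalized by an analytic family of $C^\infty$ diffeomorphisms. Here *analytic* means that the family extends to a smooth map which is holomorphic in the parameter $\lambda$. Gong [Go] gave a counterexample with finite smoothness and left the original question open.

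**Corollary 1.3.** *There is an analytic family of nonvanishing real $C^\infty$ vector fields $P^\lambda$ near $0\in\mathbf R^3$, with $\lambda$ near $0$, that no analytic family of $C^\infty$ diffeomorphisms near $0$ transforms into the span of $\partial_{x_1}$.*

We turn to earlier work. For $n=1$ the problem is the local solvability of a vector field, settled by condition (P) of Nirenberg and Treves [NT]. For $m=1$, Treves [T3] conjectured that exactness in degree $q$ is governed by the homology of the fibres in dimension $q-1$. On this conjecture see Mendoza–Treves [MT], Cordaro–Treves [CT], Chanillo–Treves [ChT] for the analytic case, and Cordaro–Hounie [CH] for the smooth case. In higher corank there are results for tube models [T2], under hypotheses on the Levi form [AH, AFN], and under commutator conditions that give $L^2$ estimates [H1, JYY]. See also the books [T4, BCH]. None of these solvability results is used here.

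Several of those results treat one degree at a time, whereas ours treat all degrees together. We do not characterize exactness in a single degree. Nor do we assert that (F) can be replaced by (H) for smooth structures with $n\ge4$.

The proof has two main points. First, Poletsky's disc formula [Po] and Bishop's equation [Bi], solved in $L^2$, give a plurisubharmonic function that controls the squared distance to the local hull. This turns the qualitative condition (C) into estimates. Second, a Koszul complex and Oka's substitution localize the Poincaré lemma to thin neighborhoods of the fibres. This gives (F) up to an exponentially small error, which we remove using the integrality of boundary matrices. We also use the Gaussian operators of Baouendi–Treves [BT] and Treves [T4], weights as in Andersson [An], and a summation over shrinking neighborhoods in the spirit of Dufresnoy [Du].

Section 2 fixes coordinates and approximates closed forms. Section 3 studies hulls. Theorem 1.2 is proved in Sections 4 and 5, Theorem 1.1 in Section 6, and Corollary 1.3 in Section 7. A lemma on currents is deferred to the appendix.

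## 2. An initial normalization and a smoothing operator

Take $p_0=0$ and $Z(0)=0$. Choose real tangent vectors $e_1,\dots,e_m$ at $0$ whose images under $dZ$ form a basis of $\mathbf C^m$, and change $Z$ linearly so that this is the standard basis. Complete $x=\operatorname{Re}Z$ to coordinates $p=(x,t)$ with $dt(e_k)=0$. After multiplying $t$ by a large constant, we have
$$Z=x+i\varphi(x,t),\qquad \varphi(0)=0,\qquad |d\varphi|\le 1/10\quad\text{on }\overline D_{r_0}.\tag{2.1}$$
Here $D_r=B^m_r\times B^n_r$ and $r_0\le 1/4$. All radii below are less than $r_0$. These changes do not affect (C), (H) or (F).

We write $\|\cdot\|_k$ for the $C^k$ norm. Positive constants $C,c$ and exponents $N$ may change from line to line. They never depend on $z,\epsilon$ or $\sigma$. Since $\epsilon\le1/2$, constants can be absorbed in $N$, and it suffices to verify (F) for small $\epsilon$. Only $|z|\le1$ matters. Put
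$$P_r(z,\epsilon)=D_r\cap\{|Z-z|<\epsilon\},\qquad T_r(z,\epsilon)=\{t\in B_r^n:|\varphi(\operatorname{Re}z,t)-\operatorname{Im}z|<\epsilon\}.$$

**Lemma 2.1.** *Condition* (F) *is equivalent to the following.*

**(F′)** *For every $r$ there are $r'<r$ and $N$ such that, for $|\operatorname{Re}z|<r'$ and $0<\epsilon\le 1/2$, every cycle $\gamma$ in $T_{r'}(z,\epsilon^N)$ bounds a chain in $T_r(z,\epsilon)$ of mass at most $\epsilon^{-N}\mathbf M(\gamma)$.*

*Proof.* Let $|\operatorname{Re}z|<r$. Then $\{\operatorname{Re}z\}\times T_r(z,\epsilon)\subset P_r(z,\epsilon)$. If $(x,t)\in P_r(z,\epsilon)$, then $t\in T_r(z,2\epsilon)$ and the segment from $(x,t)$ to $(\operatorname{Re}z,t)$ lies in $P_r(z,3\epsilon)$.

To get (F′) from (F), place the cycle at $x=\operatorname{Re}z$, fill it, and project to the $t$ space. For the converse, move the cycle to $x=\operatorname{Re}z$ along these segments. The trace of this homotopy has mass at most $C\mathbf M(\gamma)$. ∎

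Let $d=m+n$ and $W=(Z,t)$, a map onto a maximally real submanifold of $\mathbf C^d$. The vector fields $X_1,\dots,X_d$ dual to $dW_1,\dots,dW_d$ commute. The fields $L_j=X_{m+j}$ span $S$. We identify sections of $\Lambda^qS^*$ with forms in $dt$ alone, so that $\mathbb L=\sum dt_j\wedge L_j$.

If $F$ is a form in $dt$ with coefficients holomorphic in $w=(z,t)$, then $\mathbb L(F\circ W)=(d_tF)\circ W$. Let $R$ be the radial Poincaré operator in $t$. On a ball about $0$ in $\mathbf C^d$ it preserves holomorphy, is bounded in the sup norm, and satisfies $d_tR+Rd_t=I$ in positive degree.

For continuous $v$ with compact support, define the entire function
$$G_\sigma v(w)=(4\pi\sigma)^{-d/2}\int e^{-(w-W)^2/4\sigma}\,v\,\det Z_x\,dx\,dt,\qquad 0<\sigma\le1,$$
where $w^2=\sum w_a^2$. It acts on forms coefficientwise. As $\sigma\to0$, we have $G_\sigma v\circ W\to v$ uniformly [BT]. With $\Delta=\sum X_a^2$, integration by parts gives
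$$\partial_{w_a}G_\sigma v=G_\sigma X_av,\qquad \partial_\sigma G_\sigma v=G_\sigma\Delta v.\tag{2.2}$$
By (2.1),
$$\operatorname{Re}(w-W(p'))^2\ge\tfrac12|p-p'|^2-4|w-W(p)|^2.\tag{2.3}$$
Hence
$$|G_\sigma v(w)|\le C\|v\|_0\quad\text{if }|w-W(p)|\le2\sqrt\sigma\text{ for some }p.\tag{2.4}$$

Fix $r$ and $\chi\in C_c^\infty(D_r)$ with $\chi=1$ on $D_{r/2}$. The ball $\mathcal B=\{|w|<r/8\}$ contains $W(\overline D_{r/20})$. Taking $p=0$ in (2.3) gives
$$|G_\sigma v|\le Ce^{-c/\sigma}\|v\|_0\ \text{ on }\mathcal B,\quad\text{if }v=0\text{ on }D_{r/2}.\tag{2.5}$$

The next lemma is a form of the Baouendi–Treves approximation theorem.

**Lemma 2.2.** (a) *Let $g$ be a smooth function on $D_r$ with $\mathbb Lg=0$. For small $\sigma$ there is an entire function $g_\sigma$ on $\mathbf C^m$ such that*
$$|g_\sigma(z)-g(p)|\le C\sqrt\sigma\,\|g\|_1\quad\text{for } p\in D_{r/20},\ |z-Z(p)|\le\sqrt\sigma.$$
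*In particular, $|g(p)-g(p')|\le C\|g\|_1|Z(p)-Z(p')|$ on $D_{r/20}$.*

(b) *An $\mathbb L$-closed form of class $C^k$ on $D_r$, $k\ge1$, is a limit in $C^k(D_{r/20})$ of smooth $\mathbb L$-closed forms.*

*Proof.* (a) Let $G=G_\sigma(\chi g)$ and $g_\sigma(z)=G(z,0)$. By (2.2) and (2.5), $|\partial_tG|\le Ce^{-c/\sigma}\|g\|_0$ on $\mathcal B$. By (2.4), $|\partial_wG|\le C\|g\|_1$ within $2\sqrt\sigma$ of $W(p)$. Cauchy's estimate then gives $|\partial_\sigma G|\le C\sigma^{-1/2}\|g\|_1$ at $W(p)$. Integrating these bounds in $t$, $z$ and $\sigma$ proves the first claim. For the second, let $\sqrt\sigma$ decrease to $|Z(p)-Z(p')|$ if this number is small; otherwise the claim is trivial.

(b) Call the form $v$. By (2.2), $G_\sigma(\chi v)\circ W\to\chi v$ in $C^k$. By (2.5), $d_tG_\sigma(\chi v)\to0$ uniformly on $\mathcal B$. Take $\{(I-Rd_t)G_\sigma(\chi v)\}\circ W$. ∎

**Lemma 2.3.** *Let $f$ be a smooth $\mathbb L$-closed form on $D_r$, and let $K\ge1$ be an integer. There are holomorphic forms $F_*,F_0,F_1,\dots$ on $\mathcal B$ such that $d_tF_i=0$ for $i\ge 0$ and*
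$$f=\Big(F_*+\sum_iF_i\Big)\circ W\quad\text{on }D_{r/20}.$$
*Moreover, $|F_i|\le C_{f,K}4^{-iK}$ at the points of $\mathcal B$ within $2^{-i}$ of $W(D_{r/20})$.*

*Proof.* Taylor's formula in $\sigma$ gives
$$\chi f=\sum_{j<K}\frac{(-1)^j}{j!}G_1\Delta^j(\chi f)\circ W+\frac{(-1)^K}{(K-1)!}\int_0^1\sigma^{K-1}G_\sigma\Delta^K(\chi f)\circ W\,d\sigma .$$
Let $\tilde F_i$ be the entire form given by the part $4^{-i-1}\le\sigma\le4^{-i}$ of the last term. It satisfies the required bound by (2.4). Since $\mathbb L(\chi f)=0$ on $D_{r/2}$, (2.5) gives $d_t\tilde F_i=O(\exp(-c4^i))$ on $\mathcal B$. Set $F_i=(I-Rd_t)\tilde F_i$, and collect the finite sum and $\sum Rd_t\tilde F_i$ in $F_*$. ∎

## 3. Analytic discs and local hulls

Let $E_r$ be the set of centers of discs attached to $Z(\overline D_r)$. It lies in the polynomial hull of $Z(\overline D_r)$. The next result holds for every locally integrable structure.

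**Proposition 3.1.** *Let $A=Z(\overline D_{r/2})$.*

(a) *There is a plurisubharmonic function $\psi\ge0$ on $\mathbf C^m$ such that $\psi\le\operatorname{dist}(\cdot,A)^2$ and*
$$\operatorname{dist}(z,E_r)\le2\psi(z)^{1/2}\quad\text{for }|\operatorname{Re}z|\le r.$$

(b) *There is a continuous map $\Theta\colon\{|\operatorname{Re}z|\le r\}\to E_r$ with $|\Theta(z)-z|\le4\operatorname{dist}(z,A)$.*

*Proof.* We first pinch the graphs of the functions $\varphi(\cdot,t)$ together. Let $\pi$ be the nearest point projection onto $\overline B{}_r^m$. Let $\vartheta\colon\mathbf R^m\to[0,1]$ be $2/r$-Lipschitz, equal to $1$ for $|x|\le r/2$ and to $0$ for $|x|\ge r$. Put
$$\tilde\varphi(x,t)=\varphi(\pi(x),\vartheta(x)t),\qquad x\in\mathbf R^m,\ |t|\le r/2.$$
This function is $1/5$-Lipschitz in $x$, agrees with $\varphi$ on $\overline D_{r/2}$, and is independent of $t$ for $|x|\ge r$.

Give the circle its probability measure. Let $\mathcal H$ be harmonic conjugation, which has norm $1$ on $L^2$. Fix $|x_0|\le r$ and a measurable function $t(\theta)$ with $|t(\theta)|\le r/2$. By the contraction principle, Bishop's equation
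$$u=x_0-\mathcal Hv,\qquad v=\tilde\varphi(u,t)\tag{3.1}$$
has a unique solution in $L^2$. It depends continuously on $(x_0,t)\in\mathbf R^m\times L^2$. Then $u+iv$ is the boundary value of a map $h$ in the Hardy space $H^2$, with $\operatorname{Re}h(0)=x_0$.

We claim that $h$ is attached to $Z(\overline D_r)$. Suppose that $h(\zeta)=x+iy$ with $|x|\ge r$ at an interior point $\zeta$. Let $\mathbb E$ be the average for harmonic measure at $\zeta$. Since $(h-h(\zeta))^2\in H^1$, its average is zero. Also $\mathbb Ev=y$ and $\tilde\varphi(x,t(\theta))=\tilde\varphi(x,0)$. Therefore
$$\mathbb E|u-x|^2=\mathbb E|v-y|^2\le\mathbb E|v-\tilde\varphi(x,0)|^2\le\tfrac1{25}\mathbb E|u-x|^2,$$
and $h$ is constant. In all cases, then, $|u|\le r$ almost everywhere. So the boundary values of $h$ lie in $Z(\overline D_r)$, and $h$ is bounded. This proves the claim.

Now let $h_1=u_1+iv_1$ be holomorphic near the closed disc, with $\operatorname{Re}h_1(0)=x_0$. Let $p(\theta)=(x(\theta),t(\theta))\in\overline D_{r/2}$ be measurable, and solve (3.1) with this $t$. Since $u_1=x_0-\mathcal Hv_1$,
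$$\|v-v_1\|_{L^2}\le\tfrac15\|v-v_1\|_{L^2}+\|\tilde\varphi(u_1,t)-v_1\|_{L^2}.$$
The last term is at most $\frac65\|h_1-Z(p)\|_{L^2}$. Consequently
$$|h(0)-h_1(0)|\le2\|h_1-Z(p)\|_{L^2},\qquad h(0)\in E_r.\tag{3.2}$$

For (a), set
$$\psi(z)=\inf\Big\{\frac1{2\pi}\int_0^{2\pi}\operatorname{dist}(h_1(e^{i\theta}),A)^2\,d\theta:\ h_1(0)=z\Big\}.$$
Poletsky's theorem [Po] says that this disc envelope of a continuous function is plurisubharmonic. Constant discs give the upper bound. The other bound follows from (3.2) on choosing $Z(p(\theta))$ measurably to be a point of $A$ nearest to $h_1(e^{i\theta})$.

For (b), choose a locally finite partition of unity $\{\vartheta_\nu\}_{\nu\ge1}$ on $\mathbf C^m\setminus A$ and points $p_\nu\in\overline D_{r/2}$ such that
$$|z-Z(p_\nu)|<2\operatorname{dist}(z,A)\quad\text{on }\operatorname{supp}\vartheta_\nu.$$
For $z\notin A$, cut the circle into consecutive arcs of measures $\vartheta_\nu(z)$, and put $p(\theta)=p_\nu$ on the $\nu$-th arc. This element of $L^2$ depends continuously on $z$. Define $\Theta(z)=h(0)$, with $x_0=\operatorname{Re}z$, and apply (3.2) to $h_1\equiv z$. The resulting estimate shows that $\Theta$ extends continuously by the identity on $A$. ∎

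A plurisubharmonic function on $\mathbf C^m$ has the same supremum on a compact set and on its polynomial hull [H2, Theorem 4.3.4]. So (a) shows that the hull of $A$ lies in $\overline{E_r}$. This proves that the two forms of (C) in the introduction are equivalent.

## 4. The proof of sufficiency

Assume (C) and (F). We work with $\mathcal D=d_t+\overline\partial_z$ on the open sets
$$\mathcal U_r(\epsilon)=\{(z,t)\in\mathbf C^m\times\mathbf R^n:|\operatorname{Re}z|<r,\ t\in T_r(z,\epsilon)\}.$$

**Lemma 4.1.** *For every $r$ there are $r'$, $N$, $N_k$ and $C_k$ with the following property. Let $F$ be a form in $dt,d\bar z$ on $\mathcal U_r(\epsilon)$ whose derivatives of each order are bounded. Suppose that $F$ has degree $j$ in $dt$ and $d_tF=0$.*

*If $j=0$, then $F$ is independent of $t$ on $\mathcal U_{r'}(\epsilon^N)$. If $j\ge1$, then $F=d_tu$ on that set, with*
$$\|u\|_k\le C_k\epsilon^{-N_k}\|F\|_k\quad\text{for all }k.$$

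*Proof.* For $j=0$, apply (F′) to the difference of two point masses. Let $j\ge1$. We may ignore the factors $d\bar z$.

Apply (F′) twice. We obtain $r_1$ and $N$ such that, with $\delta=\epsilon^N$ and $|\operatorname{Re}z|<r_1$, there are open sets
$$T'=T_{r_1}(z,4\delta)\subset T''\subset T=T_r(z,\epsilon/2)$$
with two properties. Cycles in $T'$ bound in $T''$ with mass ratio at most $\epsilon^{-N}$, and cycles in $T''$ bound in $T$. We may assume $2\delta<\min(r_1,\epsilon/2)$.

Let $\beta$ be a closed $j$-form on $T$, and let $\eta$ be a real test form of degree $n-j$ in $T'$, viewed as a $j$-chain. There is a chain $\Gamma$ in $T''$ with $\partial\Gamma=\partial\eta$ and mass at most $C\epsilon^{-N}\|d\eta\|_{L^2}$. The cycle $\eta-\Gamma$ bounds in $T$, so
$$\Big|\int\beta\wedge\eta\Big|=|\Gamma(\beta)|\le C\epsilon^{-N}\|\beta\|_0\|d\eta\|_{L^2}.$$
The Riesz representation theorem gives $v\in L^2(T')$, linear in $\beta$, with $dv=\beta$ and $\|v\|_{L^2}\le C\epsilon^{-N}\|\beta\|_0$.

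Let $\varrho_\delta$ be a mollifier of radius $\delta$, and let $\iota_s$ denote contraction with the vector $s$. Then
$$\beta-\varrho_\delta*\beta=dI_\delta\beta+I_\delta d\beta,\qquad I_\delta\beta(t)=\int\varrho_\delta(s)\int_0^1\iota_s\beta(t-\theta s)\,d\theta\,ds.\tag{4.1}$$
Thus the linear operator $h_z\beta=\varrho_\delta*v+I_\delta\beta$ satisfies $dh_z\beta=\beta$ on $T_{r_1/2}(z,3\delta)$, and $\|h_z\beta\|_k\le C_k\epsilon^{-N_k}\|\beta\|_k$ there.

Take a partition of unity $\vartheta_\nu(z)$ subordinate to balls $B(z_\nu,\delta)$, with bounded overlap and $\|\vartheta_\nu\|_k\le C_k\delta^{-k}$. For $|z-z_\nu|<\delta$ we have
$$T_r(z_\nu,\epsilon/2)\subset T_r(z,\epsilon),\qquad T_{r_1/2}(z,\delta)\subset T_{r_1/2}(z_\nu,3\delta).$$
So $u(z,\cdot)=\sum_\nu\vartheta_\nu(z)\,h_{z_\nu}F(z,\cdot)$ has the required properties on $\mathcal U_{r_1/2}(\delta)$. ∎

**Proposition 4.2.** *For every $r$ there are $\rho\in(0,r/20)$, $N_k$ and $C_k$ such that the following holds for small $\epsilon$. Let $F$ be a holomorphic $d_t$-closed $q$-form, $q\ge1$, with $|F|\le1$ on the $\epsilon$-neighborhood of $W(D_{r/20})$ in $\mathbf C^d$. Then $F\circ W=\mathbb Lu$ on $D_\rho$, with $\|u\|_k\le C_k\epsilon^{-N_k}$ for all $k$.*

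*Proof.* Call a form *moderate* if it satisfies bounds of the last type. By Cauchy's estimates, $F$ is moderate on $\mathcal U_{r/20}(\epsilon/2)$, and $\mathcal DF=0$.

Solve $d_tu_1=F$ by Lemma 4.1. The form $F-\mathcal Du_1=-\overline\partial u_1$ is $\mathcal D$-closed and has degree $q-1$ in $dt$, so it is $d_t$-closed. After $q$ such steps, and one use of the case $j=0$, we obtain
$$F=\mathcal D(u_1+\dots+u_q)+g\quad\text{on }\mathcal U_{r_1}(\delta),\qquad\delta=\epsilon^N.$$
Here all terms are moderate, and $g$ is a $\overline\partial$-closed $(0,q)$-form in $z$ alone. It is defined on the projection of $\mathcal U_{r_1}(\delta)$, which contains the $\delta/2$-neighborhood of $Z(D_{r_1/2})$.

By (C), choose $\rho<r_1/2$ with $E_{2\rho}\subset Z(D_{r_1/2})$. Let $\psi$ be given by Proposition 3.1 for the radius $2\rho$, and set
$$\Omega=\{|\operatorname{Re}z|<2\rho,\ \psi(z)<\delta^2/16\}.$$
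This is a pseudoconvex open set. It contains the $\delta/4$-neighborhood of $Z(D_\rho)$, and it lies within $\delta/2$ of $Z(D_{r_1/2})$. In particular it is bounded, and $g$ is defined on it.

Hörmander's theorem [H2, Theorem 4.4.2] gives a solution of $\overline\partial v=g$ on $\Omega$ with $\|v\|_{L^2}\le C\|g\|_{L^2}$. Take the solution of least norm. It is annihilated by the formal adjoint $\overline\partial{}^*$, so its Laplacian is a constant multiple of $\overline\partial{}^*g$. Interior estimates show that $v$ is moderate on the $\delta/8$-neighborhood of $Z(D_\rho)$.

Thus $F=\mathcal D(u_1+\dots+u_q+v)$ near $W(D_\rho)$. Substitute $z=Z$ and $d\bar z_k=\mathbb L\overline Z_k$. Since $\mathbb LZ=0$, this substitution carries $\mathcal D$ to $\mathbb L$, and it gives $u$. ∎

*Proof of sufficiency in Theorem 1.2.* Let $f$ be a smooth $\mathbb L$-closed $q$-form on $D_r$, $q\ge1$. Fix $k\ge1$ and apply Lemma 2.3 with $2K>N_k$. Absorb finitely many of the $F_i$ in $F_*$. For the others, Proposition 4.2 with $\epsilon=2^{-i}$ gives primitives of $F_i\circ W$ whose sum converges in $C^k(D_\rho)$.

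The remainder $F_*\circ W$ is then $\mathbb L$-closed on $D_\rho$. Since $W(D_\rho)$ is maximally real, $d_tF_*=0$ on $\mathcal B$, and $F_*=d_tRF_*$. We have found $u^{(k)}\in C^k(D_\rho)$ with $\mathbb Lu^{(k)}=f$, where $\rho$ is independent of $k$.

By Lemma 2.2(b), choose smooth closed forms $v_k$ with
$$\|u^{(k+1)}-u^{(k)}-v_k\|_k\le2^{-k}\quad\text{on }D_{\rho/20}.$$
Then $u=u^{(1)}+\sum_k(u^{(k+1)}-u^{(k)}-v_k)$ is smooth there, and $\mathbb Lu=f$. ∎

## 5. The proof of necessity

Assume that the Poincaré lemma holds at $0$. Our forms will now depend holomorphically on a parameter $\zeta$ in a ball $B(z,\epsilon)\subset\mathbf C^m$. For such forms, $\|\cdot\|_k$ is the supremum over $\zeta$ of the $C^k$ norm in $(x,t)$.

**Lemma 5.1.** *For every $r$ there is $r'$, and for every $l$ there are $k$ and $C$, with the following property. Every $\mathbb L$-closed form $f$ of positive degree on $D_r\times B(z,\epsilon)$ equals $\mathbb Lu$ on $D_{r'}\times B(z,\epsilon/2)$, with $\|u\|_l\le C\|f\|_k$.*

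*Proof.* Rescale $\zeta$ to the unit ball $B$. Let $\mathcal Z$ be the Fréchet space of closed $q$-forms on $D_r$, without parameter. Let $\mathcal E_i$ be the Fréchet space of pairs $(f,u)$ with $f\in\mathcal Z$, $u$ smooth on $D_{r/i}$, and $\mathbb Lu=f$ there.

The images of the projections $\mathcal E_i\to\mathcal Z$ cover $\mathcal Z$. By Baire's theorem and the open mapping theorem, one projection is onto. Since $\mathcal O(B)$ is nuclear and completed projective tensor products of Fréchet spaces preserve surjections [T1], the map $\mathcal O(B,\mathcal E_i)\to\mathcal O(B,\mathcal Z)$ is onto. It is therefore open, which gives the estimate with $r'=r/(2i)$. ∎

Adjoin anticommuting generators $e_1,\dots,e_m$ of degree $-1$, which also anticommute with the $dt_j$. Put $\mathbb Le_k=0$. Let $\kappa$ be the odd derivation with $\kappa e_k=Z_k-\zeta_k$ that vanishes on forms in $dt$. Since $\mathbb LZ=0$, the operator $\nabla=\mathbb L+\kappa$ satisfies $\nabla^2=0$.

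**Lemma 5.2.** *For every $r$ there are $r'$ and $c$, and for every $l$ there are $k$ and $C$, with the following property. Let $a$ have total degree $j\ge-1$ on $D_r\times B(z,\epsilon)$, and suppose that $\nabla a$ contains no $dt$. Then*
$$a=\nabla b+a'\quad\text{on }D_{r'}\times B(z,c\epsilon),$$
*where $a'$ has degree $j$ and contains no $dt$, and $\|b\|_l+\|a'\|_l\le C\|a\|_k$.*

*Proof.* Let $a_s$ be the component of $a$ with the largest number $s$ of factors $e_k$. Its degree in $dt$ is $j+s$. If $j+s=0$, we are done. Otherwise $\mathbb La_s$, a component of $\nabla a$, vanishes. Lemma 5.1 gives $a_s=\mathbb Lb_s$, and $a-\nabla b_s$ has fewer factors $e_k$.

The process stops after at most $m+1$ steps. The domains do not depend on the orders of the norms, so these orders can be chosen starting from the last step. ∎

Where $|Z-z|>|\zeta-z|$, define
$$\tau=\frac{\sum\overline{(Z_k-z_k)}\,e_k}{\sum\overline{(Z_k-z_k)}(Z_k-\zeta_k)},\qquad \alpha=\tau\wedge(1+\mathbb L\tau)^{-1}.$$
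The inverse is a finite geometric series. Since $\nabla\tau=1+\mathbb L\tau$ is even and $\nabla$-closed,
$$\nabla\alpha=1.\tag{5.1}$$

*Proof of* (C). Let $z\notin Z(\overline D_r)$. For small $\epsilon$, $\alpha$ is defined on $D_r\times B(z,\epsilon)$. Apply Lemma 5.2 to it and set $\zeta=z$. We get $a'=\sum g_ke_k$ with $\nabla a'=1$, that is,
$$\mathbb Lg_k=0,\qquad\sum(Z_k-z_k)g_k=1\quad\text{on }D_{r'}.$$
By Lemma 2.2(a), for small $\sigma$ the entire function $1-\sum(\zeta_k-z_k)g_{k,\sigma}(\zeta)$ has modulus at most $1/2$ on $Z(\overline D_{r'/40})$. It equals $1$ at $z$. Since $r'$ is independent of $z$, the polynomial hull of $Z(\overline D_{r'/40})$ lies in $Z(\overline D_r)$. ∎

We next localize the Poincaré lemma near the fibres.

**Proposition 5.3.** *For every $r$ there are $r'$ and $c$, and for every $l$ there are $k$ and $N$, with the following property. Let $f$ be a smooth $\mathbb L$-closed $q$-form on $P_r(z,\epsilon)$.*

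(a) *If $q\ge1$, then $f=\mathbb Lu$ on $P_{r'}(z,c\epsilon)$, with $\|u\|_l\le\epsilon^{-N}\|f\|_k$.*

(b) *If $q=0$, then $|f(p)-f(p')|\le\epsilon^{-N}\|f\|_k|Z(p)-Z(p')|$ on $P_{r'}(z,c\epsilon)$.*

*Proof.* Let $\chi=\chi_0((Z-z)/\epsilon)$, where $\chi_0$ is smooth, is supported in the open unit ball, and equals $1$ on the ball of radius $1/2$. For $|\zeta-z|<\epsilon/4$, put
$$\omega=1-\nabla((1-\chi)\alpha)=\chi+\mathbb L\chi\wedge\alpha.$$
Then $f\wedge\omega$ extends by zero to $D_r$. It is $\nabla$-closed, and $\|f\wedge\omega\|_k\le\epsilon^{-N}\|f\|_k$. Lemma 5.2 gives $f\wedge\omega=\nabla b+a'$.

Where $|Z-z|<\epsilon/2$ we have $\omega=1$. There the component without any $e_k$ reads
$$f=\mathbb Lb_0+\kappa b_1+a'.$$
Substitute $\zeta=Z$. This commutes with $\mathbb L$ and kills $\kappa b_1$.

If $q\ge1$, then $a'=0$ for reasons of degree, and (a) follows from Cauchy's estimates in $\zeta$. If $q=0$, then $b_0=0$ and $f(p)=a'(p,Z(p))$, with $\mathbb La'=0$ on a fixed box. Now (b) follows from Lemma 2.2(a) in the first variable and Cauchy's estimates in the second. ∎

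*Proof of* (F). We verify (F′). Fix a small $r$, let $z=x_0+iy_0$ with $|x_0|$ small, and put $T=T_r(z,\epsilon)$. Let $Y$ be the closed $\epsilon$-neighborhood of $T$. A form $\beta(t)$ on $T$ is also a form on $P_r(z,\epsilon/2)$, with $\mathbb L\beta=d\beta$.

*Cycles of dimension $0$.* Apply Proposition 5.3(b) to the indicator function of a component of $T$. It follows that $T_{r'}(z,\epsilon^N)$ lies in one component of $T$ when $N$ is large. The case $j=0$ of Lemma A.1 supplies the filling.

*Cycles of dimension $j\ge1$.* Let $\beta$ be a $j$-form on $T$ with bounded derivatives. Apply Proposition 5.3(a) first to $d\beta$, obtaining $u$, and then to $\beta-u$. This gives
$$\beta=u+\mathbb Lv\ \text{ on }P_{r'}(z,c\epsilon),\qquad\|u\|_0\le\epsilon^{-N}\|d\beta\|_k,\quad\|v\|_0\le\epsilon^{-N}\|\beta\|_{k+1}.\tag{5.2}$$

Let $\delta=\epsilon^{n+2}$ and $|x_0|<r'/2$. Choose a cutoff $\vartheta(x)$ supported in $|x-x_0|<c\epsilon/2$, equal to $1$ for $|x-x_0|\le c\epsilon/4$, with $|d\vartheta|\le C/\epsilon$. For $t\in T_{r'}(z,\delta)$ and $\sigma>0$, define
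$$J_\sigma g(t)=(4\pi\sigma)^{-m/2}\int\vartheta(x)\,e^{-(Z-z)^2/4\sigma}\,g(x,t)\det Z_x\,dx.$$
For small $\epsilon$, the integration takes place in $P_{r'}(z,c\epsilon)$. By (2.3),
$$\operatorname{Re}(Z-z)^2\ge\tfrac12|x-x_0|^2-4\delta^2.$$
The right side is at least $c^2\epsilon^2/64$ when $|x-x_0|\ge c\epsilon/4$. We deduce, for some $c'>0$,
$$
\begin{aligned}
|J_\sigma u|&\le Ce^{\delta^2/\sigma}\|u\|_0,\\
|J_\sigma\mathbb Lv-dJ_\sigma v|&\le C\epsilon^{-1}e^{-c'\epsilon^2/\sigma}\|v\|_0,\\
|J_\sigma1-1|&\le Ce^{-c'\epsilon^2/\sigma}.
\end{aligned}
$$
The first bound is immediate. For the second, use $d_t\int g\det Z_x\,dx=\int\mathbb Lg\,\det Z_x\,dx$, valid for $g$ with compact support in $x$. Only the term containing $\mathbb L\vartheta$ remains. For the third, deform the graph over $|x-x_0|\le c\epsilon/4$ to a real ball by
$$x-x_0+is(\varphi(x,t)-y_0),\qquad 0\le s\le1,$$
and apply Stokes' theorem to the closed form $e^{-\zeta^2/4\sigma}d\zeta_1\wedge\dots\wedge d\zeta_m$. The lower bound $c^2\epsilon^2/64$ for $\operatorname{Re}\zeta^2$ persists on the lateral boundary.

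Apply $J_\sigma$ to (5.2), noting that $J_\sigma\beta=(J_\sigma1)\beta$. For every $j$-cycle $\gamma$ in $T_{r'}(z,\delta)$ we obtain
$$|\gamma(\beta)|\le\epsilon^{-N}\mathbf M(\gamma)\big(e^{\delta^2/\sigma}\|d\beta\|_k+e^{-c'\epsilon^2/\sigma}\|\beta\|_{k+1}\big).\tag{5.3}$$

We use (5.3) twice. First, if $d\beta=0$, letting $\sigma\to0$ gives $\gamma(\beta)=0$. So $\gamma$ annihilates all forms that are closed near $Y$.

Second, take $\sigma=\delta^2$ and apply (5.3) to $\varrho_\epsilon*\beta$, where $\beta$ is any smooth form on $\mathbf R^n$. By (4.1), $\gamma(\beta-\varrho_\epsilon*\beta)=\gamma(I_\epsilon d\beta)$. Hence
$$|\gamma(\beta)|\le\epsilon^{-N}\mathbf M(\gamma)\Big(\sup_Y|d\beta|+\exp(-c'\epsilon^{-2n-2})\sup_Y|\beta|\Big).$$
By the Hahn–Banach theorem, $\gamma=\partial\Gamma_1+\gamma_1$, with chains in $Y$ satisfying
$$\mathbf M(\Gamma_1)\le\epsilon^{-N}\mathbf M(\gamma),\qquad\mathbf M(\gamma_1)\le\epsilon^{-N}\exp(-c'\epsilon^{-2n-2})\mathbf M(\gamma).$$
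The cycle $\gamma_1$ also annihilates the forms closed near $Y$. By Lemma A.1 it bounds a chain of mass at most $\exp(C\epsilon^{-n})\mathbf M(\gamma_1)$, which is at most $\mathbf M(\gamma)$ for small $\epsilon$.

In every dimension the filling lies within $C\epsilon$ of $T$, hence in $T_{2r}(z,C'\epsilon)$. Replacing $\epsilon$ by $\epsilon/C'$ gives (F′). This completes the proof of Theorem 1.2. ∎

## 6. The proof for analytic structures and for rank at most three

Condition (F) always implies (H). Indeed, a Čech class on the compact set $U\cap Z^{-1}(z)$ is represented by a closed form on a neighborhood of it. That neighborhood contains $U\cap\{|Z-z|\le\epsilon\}$ for some $\epsilon$. By (F), with $V$ open, the form annihilates all cycles in $V\cap\{|Z-z|<\epsilon^N\}$. So it is exact there, or constant in degree $0$.

It remains to derive (F) from (C) and (H) under the hypotheses of Theorem 1.1. The first step is a Vietoris–Begle argument, valid for all smooth structures.

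**Lemma 6.1.** *Assume* (C) *and* (H). *For every $r$ there are $r'$ and $c$ such that every cycle in $P_{r'}(z,c\epsilon)$ annihilates the closed forms on $P_r(z,\epsilon)$.*

*Proof.* Choose closed boxes $V_0\subset\dots\subset V_{d+1}\subset D_r$ such that (H) holds for each consecutive pair. Choose $r'$ with $\overline D_{2r'}\subset V_0$ and $E_{2r'}\subset Z(V_0)$. Put
$$A=Z(V_0)\cap\overline B(z,\epsilon/2),\qquad A'=Z(\overline D_{r'})\cap\overline B(z,c\epsilon),\qquad c=1/20.$$
We may assume that $A'$ is nonempty. Contract it linearly to one of its points, and compose with the map $\Theta$ of Proposition 3.1 for the radius $2r'$. The homotopy stays within $9c\epsilon$ of $z$. So the inclusion $A'\subset A$ is null-homotopic.

The compact sets $Y_i=V_i\cap Z^{-1}(A)$ map onto $A$. Let $\mathcal C_i$ be the cone of $\mathbf R_A\to RZ_*\mathbf R_{Y_i}$. By proper base change, the stalks of its cohomology sheaves are the reduced cohomology groups of the fibres. They occur only in degrees $0,\dots,d$.

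By (H), each restriction $\mathcal C_{i+1}\to\mathcal C_i$ is zero on cohomology sheaves. It therefore raises the filtration in the hypercohomology spectral sequence. There are at most $d+1$ nonzero rows, so $\mathcal C_{d+1}\to\mathcal C_0$ is zero on hypercohomology.

Thus every class on $Y_{d+1}$ restricts on $Y_0$ to the pullback of a class on $A$. Since $Z$ maps $P_{r'}(z,c\epsilon)$ into $A'$, the class is zero on that set, or constant in degree $0$. Apply this to the class of a closed form on $P_r(z,\epsilon)\supset Y_{d+1}$. ∎

*Proof of Theorem 1.1.* **Case 1: $n\le3$.** By Lemma 6.1, a cycle in $T_{r'}(z,c\epsilon)$, placed at $x=\operatorname{Re}z$, annihilates the closed forms on $T_r(z,2\epsilon)$. A nonzero cycle in $\mathbf R^n$ has dimension at most $n-1$, hence dimension $0$, $n-2$ or $n-1$. Lemma A.1 gives (F′).

**Case 2: $Z$ is real analytic.** We use three facts about globally subanalytic sets [vD, DM]. Compact sets can be subanalytically triangulated. A family is subanalytically trivial over each piece of a finite subanalytic partition of its parameter space (Hardt's theorem). A positive subanalytic function of $\eta>0$ is bounded below by a power of $\eta$ near $0$.

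Let $Q\subset\mathbf C^m\times\mathbf R$ be a large compact cube. For $a=(z',s)\in Q$, put
$$A_a=\overline D_r\cap\{|Z-z'|\le s\}.$$
There is a closed, nowhere dense, subanalytic set $\Sigma\supset\partial Q$ with the following property. Over each of the finitely many components of $Q\setminus\Sigma$, the family is trivialized by homeomorphisms $h_a\colon K\to A_a$, where $K$ is a compact polyhedron. Compactness and the third fact give $N_1$ such that, for small $\eta$:

1. every point of $Q$ is within $\eta$ of some $a\in Q$ with $\operatorname{dist}(a,\Sigma)\ge\eta^{N_1}$;
2. if $\operatorname{dist}(a,\Sigma)\ge\eta$, then $h_a$ and $h_a^{-1}$ oscillate by at most $\eta$ on sets of diameter at most $\eta^{N_1}$.

For each $K$, fix a Lipschitz retraction $\pi$ onto $K$ from a compact Euclidean neighborhood $\mathcal N$.

Let $\gamma$ be a cycle in $P_{r'}(z,c\epsilon)$. Choose $a$ within $\epsilon$ of $(z,4\epsilon)$ with $\operatorname{dist}(a,\Sigma)\ge\epsilon^{N_1}$. Then
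$$P_r(z,\epsilon)\subset A_a\subset\{|Z-z|\le6\epsilon\}.$$
By (2), partitions of unity whose mesh is a power of $\epsilon$ give smooth maps $h$ near $\mathcal N$ and $g$ near $A_a$ such that
$$|h-h_a\circ\pi|\le\epsilon,\quad|dh|\le\epsilon^{-N_2},\qquad|g-h_a^{-1}|\le\epsilon^{N_2+1},\quad|dg|\le\epsilon^{-N_3}.$$
In particular, $|h\circ g-\mathrm{id}|\le2\epsilon$ on $A_a$.

By Lemma 6.1, $g_*\gamma$ annihilates the forms closed near a fixed small compact neighborhood of $K$. Lemma A.1, used at a fixed scale, gives $g_*\gamma=\partial\Gamma$, with $\Gamma$ in $\mathcal N$ and $\mathbf M(\Gamma)\le C\mathbf M(g_*\gamma)$.

Add to $h_*\Gamma$ the trace of $\gamma$ under the straight homotopy from $h\circ g$ to the identity. The sum has boundary $\gamma$ and mass at most $\epsilon^{-N}\mathbf M(\gamma)$. It lies within $2\epsilon$ of $A_a$, hence in $P_{2r}(z,C\epsilon)$. This proves (F). ∎

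## 7. Analytic families of Frobenius structures

*Proof of Corollary 1.3.* On $\mathbf R^2\times\mathbf C$, with coordinates $(x,y,\lambda)$, consider the structure spanned by the commuting vector fields
$$\partial_{\bar\lambda},\qquad L=\partial_x+\lambda\partial_y.$$
It is a chart of the blow-up studied by Eastwood and Graham [EG]. Its first integrals are $Z=(\lambda,y-\lambda x)$.

For small $a>0$, the disc
$$\zeta\mapsto\big(a\zeta,\ ia^2(1-\zeta^2)/2\big)$$
is attached to the image of a small neighborhood of $0$: at $\zeta=e^{i\theta}$, take $\lambda=ae^{i\theta}$ and $x=-a\sin\theta$, and solve for the real number $y$. Its center $(0,ia^2/2)$ is not a value of $Z$. So (C) fails, and by Theorem 1.2 so does the Poincaré lemma.

The Cauchy transform in $\lambda$ gives exactness in degree $2$. It also reduces degree $1$ to the equation $Lu=f$ for smooth germs holomorphic in $\lambda$. Hence this equation has no such solution for some $f$. Write $f=f_1+if_2$, with both terms $f_1,f_2$ holomorphic in $\lambda$ and real for real $\lambda$. One of them again admits no solution, so we may assume that $f$ is real for real $\lambda$.

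On $\mathbf R^3$, with coordinates $(x,y,s)$, put
$$P^\lambda=\partial_x+\lambda\partial_y+f(x,y,\lambda)\,s\,\partial_s.$$
Suppose that an analytic family of diffeomorphisms transforms $P^\lambda$ into the span of $\partial_{x_1}$. Its last two components are annihilated by $P^\lambda$ for real $\lambda$, and hence for complex $\lambda$. At the origin, with $\lambda=0$, their differentials span $dy$ and $ds$. So one of them, $h$, has $\partial_sh(0)\ne0$.

The function $g=\partial_sh|_{s=0}$ satisfies $Lg+fg=0$. Thus $u=-\log g$ is smooth, is holomorphic in $\lambda$, and solves $Lu=f$. This is a contradiction. ∎

## Appendix A. Filling cycles at a given scale

We use the Federer–Fleming deformation theorem [Fe, 4.2.9]. A real normal current $\Gamma$ in $\mathbf R^n$ can be written $\Gamma=P+Q+\partial Q'$, where $P$ is a real combination of cells of the cubical grid of mesh $\epsilon$, and
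$$\mathbf M(\partial P)\le C\mathbf M(\partial\Gamma),\qquad\mathbf M(Q)\le C\epsilon\mathbf M(\partial\Gamma).$$
All supports lie within $C\epsilon$ of the support of $\Gamma$.

**Lemma A.1.** *Let $Y$ be a compact subset of the unit ball of $\mathbf R^n$, and let $0<\epsilon\le1/2$. Let $\gamma$ be a $j$-cycle in $Y$ that annihilates every smooth form closed near $Y$. Then $\gamma$ bounds a chain within $C\epsilon$ of $Y$ whose mass is at most*
$$\exp(C\epsilon^{-n})\,\mathbf M(\gamma).$$
*If $j\in\{0,n-2,n-1\}$, the mass can be taken at most $\epsilon^{-C}\mathbf M(\gamma)$. Here $C$ depends only on $n$.*

*Proof.* By mollification, (4.1) and Poincaré duality, $\gamma$ bounds some chain in the $\epsilon$-neighborhood of $Y$. Deforming that chain gives $\gamma=\partial P+\partial Q$, with $\mathbf M(\partial P)+\mathbf M(Q)\le C\mathbf M(\gamma)$.

Let $\mathcal K$ be the complex of closed grid cubes that meet the support of $P$. It has at most $C\epsilon^{-n}$ cells. It remains to replace $P$ by a small chain $P'$ of $\mathcal K$ with the same boundary. On cellular chains, mass and the $\ell^1$, $\ell^2$, $\ell^\infty$ norms are equivalent up to powers of $\epsilon$.

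The boundary matrix $B$ of $\mathcal K$ has integer entries and operator norm at most $C$. The product of the nonzero eigenvalues of $B^{\mathsf T}B$ is, up to sign, a coefficient of its characteristic polynomial. It is therefore at least $1$. So every nonzero singular value of $B$ is at least $\exp(-C\epsilon^{-n})$. Taking $P'$ of least $\ell^2$ norm proves the first bound. (This integrality device is familiar from Lück [Lü].)

If $j=0$, take $P'$ on a spanning forest of $\mathcal K$. Each of its coefficients is at most $\|\partial P\|_{\ell^1}$ in modulus.

If $j=n-1$, then $P$ is a finitely supported function on the $n$-cubes, whose jumps are the coefficients of $\partial P$. So $P$ itself satisfies the same bound.

If $j=n-2$, sweep $\partial P$ successively along the coordinate axes. This gives a cellular chain $P_0$ in a cube of bounded size, with $\partial P_0=\partial P$ and $\|P_0\|_{\ell^1}\le C\epsilon^{-1}\|\partial P\|_{\ell^1}$. Write $P-P_0=\partial E$, where $E$ is a finitely supported function on the $n$-cubes.

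Join two adjacent $n$-cubes when their common face is not in $\mathcal K$. Across such a face, the jump of $E$ is prescribed by $P_0$. On each finite component of this graph, subtract a constant so that $E$ vanishes at one cube. The resulting function $E'$ has the same jumps across these faces, and $|E'|\le\|P_0\|_{\ell^1}$. Then $P'=P_0+\partial E'$ is supported in $\mathcal K$ and has the required bound. ∎
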